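\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\eps}{{\varepsilon}}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

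\numberwithin{equation}{section}

\title{Undecidability of the existence of rational curves over $\C((s))$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11U05; Secondary 14G05, 14J28, 12J10}
\keywords{Hilbert's tenth problem, rational curve, henselian field, Kummer surface, complex multiplication}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether a smooth projective variety over $\C((s))$ contains a rational curve defined over $\C((s))$. The same holds over every henselian valued field of residue characteristic zero and transcendence degree at least three that is neither algebraically closed nor real closed. Over $\C$, we show that no algorithm decides whether two given points of a smooth projective variety lie on a rational curve. In both results the coefficients of the input lie in a fixed finitely generated field.
\end{abstract}

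\maketitle

\section{Introduction}

By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat70}, every listable set of integers is Diophantine, and so the existence of an integral point on a variety is undecidable. The same is now known for rational points over $\Q$, by \cite{OAI26} and \cite{BB26}. In this paper we look for rational curves in place of rational points. A \textit{rational curve} on a variety $X$ over a field $k$ will always mean a nonconstant $k$-morphism $\PP^1_k \to X$.

\begin{question}
\label{Q: main}
Let $k$ be a field, and let $F \subseteq k$ be a finitely generated subfield. Is there an algorithm that decides, given a smooth projective variety $X$ over $F$, whether $X_k$ has a rational curve?
\end{question}

This is a case of the geometric form of Hilbert's tenth problem studied by Pheidas and Zahidi \cite{PZ99}, \cite{PZ00}. There one solves equations in $k(t)$ and may require an unknown to be nonconstant, but $t$ may not appear in the coefficients. They proved undecidability for polynomial rings in this language, and left the case of rational function fields open.

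When $t$ is allowed as a coefficient, much more is known. Undecidability was proved by Denef \cite{Den78} for formally real $k$, by Kim and Roush \cite{KR95} for $p$-adic $k$ with $p$ odd, and by Demeyer \cite{Dem09} for a class of valued fields that includes $\C((s))$. These proofs use quadratic forms to test a function at a particular place of $k(t)$. They do not apply to Question \ref{Q: main}, because a rational curve comes with no preferred parameter. Substituting a rational function for $t$ may make the quadratic forms isotropic, and may also add points to the elliptic curves that encode the integers.

If the existence of $k$-points is undecidable, one can use products with $\PP^1$ to answer Question \ref{Q: main}. It is therefore of most interest for fields such as $\C((s))$, whose whole first-order theory is decidable \cite{AK66}. We are not aware of a published answer for any such field of characteristic zero. We prove the following theorem:

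\begin{thm}
\label{T: main}
Let $k$ be a field with a nontrivial henselian valuation of residue characteristic zero. Suppose that $k$ has transcendence degree at least $3$ over $\Q$, and is neither algebraically closed nor real closed. Then there is a finitely generated subfield $F \subseteq k$ such that no algorithm decides, given a smooth projective geometrically connected variety $X$ over $F$, whether $X_k$ has a rational curve.
\end{thm}

For $k = \C((s))$, one may take $F = \Q(i, c_1, c_2, s)$, where $c_1, c_2$ are any two algebraically independent complex numbers. Over $\C$ itself, we obtain undecidability after marking two points.

\begin{thm}
\label{T: pointed}
Let $\tau \in \C$ be transcendental, and let $A \subseteq \Z$ be listable. There exist a smooth projective geometrically connected variety $X$, a point $q \in X$, and a closed embedding $p \colon \PP^1 \to X$, all defined over $\Q(\tau)$, such that
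$$\{m \in \C \mid \text{some rational curve on } X_{\C} \text{ passes through } p(m) \text{ and } q\} = A.$$
In particular, for a suitable fixed $X$, no algorithm decides whether two given $\Q(\tau)$-points of $X$ lie on a rational curve on $X_\C$.
\end{thm}

We do not settle Question \ref{Q: main} for $k = \C$ or $k = \R$, nor Hilbert's tenth problem over $\C(t)$; see \cite{DF26} for the present state of knowledge about that field. Our proofs also make essential use of the transcendental coefficients.

The proof of Theorem \ref{T: main} encodes rational numbers as slopes. The pairs of isogenous elliptic curves form a countable union of curves in the plane. Infinitely many branches of this union pass through a point $(E, E)$ where $E$ has complex multiplication by $\Z[i]$, and their slopes are the elements of norm one in $\Q(i)$. A valuation can read off these slopes. This reduces the theorem to Hilbert's tenth problem over $\Q$, once we have a variety that has a rational curve only when two given elliptic curves are isogenous.

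It is well known that isogenies are detected by the sections of an elliptic fibration on a Kummer surface. This underlies \cite{Den78}, and is used to study $\C(t)$ in \cite{Sca25} and \cite{DF26}. A Kummer surface has many rational curves that are not sections, and we remove them by a quadratic base change with transcendental branch points. The closest earlier results that we know are those of Moret-Bailly \cite{MB05}, who controls the sections after a sufficiently general base change, and of Ulmer \cite{Ulm17}, who determines the rational curves on a very general elliptic surface with $p_g \geq 2$.

Section 2 treats the base change, and Section 3 the slopes. Section 4 expresses valuation conditions by projective varieties. The two theorems are proved in Section 5.


\section{A Base Change That Removes Rational Multisections}

Throughout, all fields have characteristic zero. In this section, $k_0 \subseteq \Omega$ are algebraically closed fields, and $u$ and $T$ are indeterminates.

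\begin{lemma}
\label{L: rigidity}
Let $C$ be a geometrically integral curve over $k_0(u)$ whose function field is that of a non-uniruled surface $S$ over $k_0$. Let $\tau \in \Omega \setminus k_0$, and let $t \in \Omega(T)$ be nonconstant. View $\Omega(T)$ as an extension of $k_0(u)$ by setting
$$u = \tau(t + t^{-1}).$$
Then $C(\Omega(T)) = C(k_0(u))$.
\end{lemma}
\begin{proof}
Consider the point of the scheme $C$ under a given element of $C(\Omega(T))$. Suppose that it is the generic point. Then $k_0(S)$ embeds in $k_0(B)(T)$ for some $k_0$-variety $B$ with $k_0(B) \subseteq \Omega$. This gives a dominant rational map $B \times \PP^1 \dashrightarrow S$. It is nonconstant on a general $\{b\} \times \PP^1$, because $u \notin \Omega$. Hence $S$ is uniruled, a contradiction.

So the point is closed. Its residue field is the function field of a smooth projective curve $R$ over $k_0$, with a map $u \colon R \to \PP^1$ of some degree $d$. We must show that $d = 1$. Since $u \notin \Omega$, the inclusion $k_0(R) \subseteq \Omega(T)$ gives a nonconstant map $\PP^1_\Omega \to R_\Omega$.

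The branch points of $u \colon R \to \PP^1$ lie in $\PP^1(k_0)$, so $\pm 2\tau$ are not among them. Thus $u^2 - 4\tau^2$ has exactly $2d$ zeros on $R_\Omega$, all simple. By the Riemann--Hurwitz formula, the double cover of $R_\Omega$ obtained by adjoining its square root has genus at least $d-1$. On the other hand,
$$u^2 - 4\tau^2 = \tau^2(t - t^{-1})^2$$
is a square in $\Omega(T)$. So this double cover is dominated by $\PP^1_\Omega$, and $d = 1$.
\end{proof}

For a separable cubic $f$, we write $E_f$ for the elliptic curve $w^2 = f(u)$.

\begin{lemma}
\label{L: kummer}
Let $f, g \in k_0[x]$ be separable cubics, and let $K_{f,g}$ be the curve $f(u) y^2 = g(x)$ over $k_0(u)$.
\begin{itemize}
\item[(a)] Lemma \ref{L: rigidity} applies to every geometrically integral curve over $k_0(u)$ that dominates $K_{f,g}$.
\item[(b)] If $(x,y) \in K_{f,g}(k_0(u))$ and $x \notin k_0$, then $(u,w) \mapsto (x(u), y(u)w)$ is a nonconstant morphism $E_f \to E_g$. In particular, $E_f$ and $E_g$ are isogenous.
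\end{itemize}
\end{lemma}
\begin{proof}
\hfill
\begin{itemize}
\item[(a)] The function field of $K_{f,g}$ is that of $(E_f \times E_g)/\{\pm 1\}$, which is birational to a K3 surface. A smooth projective surface dominating it carries a nonzero regular $2$-form, so it is not uniruled.
\item[(b)] We have $(yw)^2 = f(u)y^2 = g(x)$. \qedhere
\end{itemize}
\end{proof}


\section{Isogenies Near a Curve with Complex Multiplication}

\begin{notation}
For $\lambda \neq 0,1$, put $f_\lambda(x) = x(x-1)(x-\lambda)$ and $E_\lambda = E_{f_\lambda}$. For $\lambda, \lambda' \neq 0,1$, let $C(\lambda, \lambda'; u) \subseteq \PP^3$ be given by
\begin{equation}
\label{E: torsor}
uX_1^2 - X_0^2 = (u-1)X_2^2, \qquad uX_1^2 - \lambda' X_0^2 = (u-\lambda)X_3^2.
\end{equation}
This is a smooth curve of genus one whenever $u \neq 0, 1, \lambda$.
\end{notation}

\subsection{A curve of genus one that detects isogenies}

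The elliptic curve $K_{f_\lambda, f_{\lambda'}}$ always has $2$-torsion points. We use its covering \eqref{E: torsor} in order to exclude them.

\begin{prop}
\label{P: detect}
Let $k_0, \Omega, \tau, t$ be as in Lemma \ref{L: rigidity}, and let $\lambda, \lambda' \in k_0 \setminus \{0,1\}$. If $C(\lambda, \lambda'; \tau(t + t^{-1}))$ has an $\Omega(T)$-point, then $E_\lambda$ and $E_{\lambda'}$ are isogenous over $k_0$.
\end{prop}
\begin{proof}
The formulas $x = uX_1^2/X_0^2$ and $y = X_1X_2X_3/X_0^3$ define a dominant map from $C(\lambda,\lambda';u)$ to $K_{f_\lambda, f_{\lambda'}}$. By Lemmas \ref{L: rigidity} and \ref{L: kummer}(a), the equations \eqref{E: torsor} have a nonzero solution in $k_0(u)$.

Suppose that $X_0 = 0$. Then $X_1 \neq 0$, and $u/(u-1)$ is a square in $k_0(u)$, which is false. So we may take $X_0 = 1$. If $x = uX_1^2$ were constant, we would have $X_1 = 0$, and then $-1 = (u-1)X_2^2$, which is again impossible. Now apply Lemma \ref{L: kummer}(b).
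\end{proof}

\subsection{Background: the modular lambda function}

We recall some classical facts; see \cite{Lan87}, Chapters 5 and 18. The modular lambda function $\Lambda$ is a covering map from the upper half plane to $\C \setminus \{0,1\}$, with group $\Gamma(2)/\{\pm 1\}$. It satisfies
$$\Lambda(i) = 1/2, \qquad \Lambda(-1/\omega) = 1 - \Lambda(\omega).$$
There is an isomorphism $\C/(\Z + \Z\omega) \cong E_{\Lambda(\omega)}$ that sends $\omega/2$, $1/2$, $(1+\omega)/2$ to the points of order two with first coordinates $0$, $1$, $\Lambda(\omega)$, respectively. In particular, $E_{1/2}$ has endomorphism ring $\Z[i]$.

Use $s = \Lambda(\omega) - 1/2$ as a local coordinate at $\omega = i$. For $\gamma \in \GL_2^+(\Q)$, let $\psi_\gamma \in \C[[s]]$ be the Taylor series of $\Lambda(\gamma\omega)$. Let $\calP$ be the field of Puiseux series in $s$ over $\C$. The modular polynomials $\Phi_N(j(\omega), Y)$ split into factors $Y - j(\gamma\omega)$ with $\gamma \in \GL_2^+(\Q)$. The six Legendre parameters with invariant $j(\gamma\omega)$ are the $\Lambda(\gamma'\gamma\omega)$ with $\gamma' \in \SL_2(\Z)$. Therefore
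\begin{equation}
\label{E: branches}
\{\lambda' \in \calP \mid E_{\lambda'} \text{ is isogenous to } E_{1/2+s} \text{ over } \calP\} = \{\psi_\gamma \mid \gamma \in \GL_2^+(\Q)\}.
\end{equation}
All these series are algebraic over $\Q(s)$. Let $\calI$ be the set of those with constant term $1/2$.

\subsection{Slopes}

Let $L$ be the algebraic closure of $\Q(i)(s)$ in $\Q(i)((s))$. It is the henselization of $\Q(i)(s)$ at $s = 0$.

\begin{lemma}
\label{L: slopes}
\hfill
\begin{itemize}
\item[(a)] The map $\psi \mapsto \psi'(0)$ is injective on $\calI$, and its values are elements of norm one in $\Q(i)$. The series with slope $-1$ is $1/2 - s$.
\item[(b)] We have $\calI \subseteq L$.
\item[(c)] For every even integer $n$, there exists $\psi \in \calI$ such that $\psi'(0) = (1-ni)/(1+ni)$ and $C(1/2+s, \psi; u)$ has an $L(u)$-point.
\end{itemize}
\end{lemma}
\begin{proof}
\hfill
\begin{itemize}
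\item[(a)] Suppose that $\psi_\gamma(0) = 1/2$. Multiplying $\gamma$ on the left by an element of $\Gamma(2)$ does not change $\psi_\gamma$, so we may assume that $\gamma i = i$. Then $\gamma\omega = (d\omega - c)/(c\omega + d)$ with $c, d \in \Q$. The number $\psi_\gamma'(0)$ is the derivative of this map at $i$, namely $(d - ci)/(d + ci)$. It determines $(c:d)$, and hence $\psi_\gamma$. The slope $-1$ occurs for $\gamma\omega = -1/\omega$.

\item[(b)] The group $\Aut(\C/\Q(i))$ acts on $\C[[s]]$ through the coefficients. It preserves $\calI$, by \eqref{E: branches}. It fixes the slopes, so by (a) it fixes every element of $\calI$.

\item[(c)] Let $\gamma\omega = (\omega - n)/(n\omega + 1)$ and $\psi = \psi_\gamma$. The slope was computed in (a). Multiplication by $(1+n^2)/(n\omega+1)$ sends $1$ to $1 - n\gamma\omega$, and $\omega$ to $n + \gamma\omega$. So it induces an isogeny $E_{\Lambda(\omega)} \to E_{\Lambda(\gamma\omega)}$. As $n$ is even, this isogeny matches the three points of order two in the order listed above.

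Evaluation at a small transcendental value of $s$ embeds $\Q(i)(s,\psi)$ in $\C$. Hence there is an isogeny $\varphi \colon E_{1/2+s} \to E_\psi$ over $\overline{\Q(s)}$ with the same matching property. Write $\varphi(u,w) = (x(u), y(u)w)$, and let $\mu$ be the factor by which $\varphi$ multiplies the standard invariant differentials.

We claim that $\mu \in L$ and that $\varphi$ is defined over $L$. The two curves have no complex multiplication, so the absolute Galois group of $L$ sends $\varphi$ to $\pm \varphi$, and $\mu$ to $\pm\mu$ accordingly. Thus $\mu^2 \in L$. Both curves have good reduction $E_{1/2}$ at $s = 0$, and $\varphi$ reduces to a nonzero endomorphism of $E_{1/2}$. So $\mu$ is a unit whose residue lies in $\Z[i]$. By Hensel's lemma, $\mu^2$ is a square in $L$, and the claim follows.

Now consider the three functions
$$\frac{x(u)}{u}, \qquad \frac{x(u) - 1}{u - 1}, \qquad \frac{x(u) - \psi}{u - 1/2 - s}$$
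in $L(u)$. Since $\varphi$ is \'etale and matches the points of order two, each has order $0$ at $u = 0, 1, 1/2+s, \infty$, and even order at all other points. Each takes the value $\mu^{-2}$ at $u = \infty$. So they are the squares of elements $X_1, X_2, X_3 \in L(u)$. Together with $X_0 = 1$, these solve \eqref{E: torsor}. \qedhere
\end{itemize}
\end{proof}

\subsection{Reading slopes in a henselian field}

From now on, $k$ is a field with a nontrivial henselian valuation $v$ of residue characteristic zero. We write $\calO$ for its valuation ring and $\mm$ for the maximal ideal. The unique extension of $v$ to $\overline{k}$ is also denoted by $v$.

\begin{prop}
\label{P: slopes}
Suppose that $i \in k$. Let $\eps \in \mm$ be nonzero, and for $e \neq -\eps$ put
$$\xi(e) = i\,\frac{e - \eps}{e + \eps}.$$
\begin{itemize}
\item[(a)] Let $e \in \mm$ with $e \neq -\eps$. If $E_{1/2+\eps}$ and $E_{1/2+e}$ are isogenous over $\overline{k}$, then $\xi(e) \in \Q + \mm$.
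\item[(b)] For every even integer $n$, there exists $e \in \eps\calO$ such that $e + \eps \in \eps\calO^\times$, $\xi(e) \in n + \eps\calO$, and $C(1/2+\eps, 1/2+e; u)$ has a $k(u)$-point.
\end{itemize}
\end{prop}
\begin{proof}
The valuation $v$ is trivial on $\Q(i)$. So $\eps$ is transcendental, and $v$ restricts to the $\eps$-adic valuation on $\Q(i)(\eps)$. We identify this field with $\Q(i)(s)$ by sending $\eps$ to $s$.
\begin{itemize}
\item[(a)] The element $e$ is algebraic over $\Q(\eps)$. All extensions of a valuation to an algebraic closure are conjugate, so our identification extends to an embedding of valued fields $\Q(i)(\eps, e) \to \calP$. By \eqref{E: branches}, it sends $1/2+e$ to some $\psi \in \calI$. By Lemma \ref{L: slopes}(a), the slope $\beta = \psi'(0)$ has norm one, and $\beta \neq -1$ because $e \neq -\eps$. So $\xi(e)$ is congruent modulo $\mm$ to $i(\beta-1)/(\beta+1)$, which is rational.
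\item[(b)] Since $k$ is henselian, the identification extends to an embedding of valued fields $L \to k$. Take $e$ to be the image of $\psi - 1/2$, with $\psi$ as in Lemma \ref{L: slopes}(c). Then $e \in \beta\eps + \eps^2\calO$ for $\beta = (1-ni)/(1+ni)$. Finally, $\beta \neq -1$ and $i(\beta-1)/(\beta+1) = n$. \qedhere
\end{itemize}
\end{proof}


\section{Imposing Valuation Conditions by Projective Varieties}

In this section we assume that $k$ is not algebraically closed. Such a field has a bounded Diophantine neighborhood of $0$, as is known from the work of Prestel and Ziegler \cite{PrZ78}. We obtain one from the integrality of traces of elements of norm one, which is used for quaternion algebras in \cite{Poo09} and in \cite{Par13}, Section 2.

\begin{lemma}
\label{L: rho}
There exist $\rho \in k(z)$ and a nonzero $\delta \in \mm$ such that $\rho(0) = 0$, $\rho(\PP^1(k)) \subseteq \mm$, and $\delta\calO \subseteq \rho(\mm)$.
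\end{lemma}
\begin{proof}
Let $k'/k$ be an extension of finite degree $d \geq 2$. Choose $\theta \in k' \setminus k$ with $v(\theta) > 0$. As the trace form is nondegenerate, there exists $b \in k'$ with $\Tr(b) = 0$ and $\Tr(\theta b) \neq 0$. In particular, $b \notin k$. Put
$$\alpha(z) = \frac{(1+bz)^d}{\Nm(1+bz)}, \qquad \rho(z) = \Tr\bigl(\theta(\alpha(z) - 1)\bigr).$$
For every $z \in \PP^1(k)$, the element $\alpha(z) \in k'$ is defined and has norm one. Conjugate elements have the same valuation, so $\alpha(z)$ is a unit and $\rho(z) \in \mm$. Also, $\rho(0) = 0$, and $c := \rho'(0) = d\Tr(\theta b)$ is nonzero.

Write $\rho = P/Q$ with $P, Q \in k[z]$ and $Q(0) = 1$. If $\pi \in \mm \setminus \{0\}$ has sufficiently large valuation, then for every $a \in \calO$ the polynomial
$$(c\pi)^{-1}P(\pi z) - aQ(\pi z)$$
lies in $\calO[z]$ and is congruent to $z - a$ modulo $\mm$. By Hensel's lemma it has a root in $\calO$. So $c\pi\calO \subseteq \rho(\mm)$, and we take $\delta = c\pi$.
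\end{proof}

\begin{example}
\label{Ex: laurent}
For $k = \C((s))$, take $\theta = b = \sqrt{s}$. Then $\rho(z) = 4sz/(1-sz^2)$, and we can take $\delta = s^2$.
\end{example}

\begin{notation}
Fix $\rho$ and $\delta$ as above, and a nonzero $\eps \in \delta\calO$. Let $F \subseteq k$ be a finitely generated field containing $\eps$ and the coefficients of $\rho$. Further,
\begin{itemize}
\item $D$ is the projective elliptic curve $y^2 = z^3 + 1$. We regard $\rho(z)$ as a function on $D$, and let $D^\circ$ be the complement of its poles.
\item $W := D^\circ \times D^\circ$, and $\sigma \colon W \to \A^1$ is given by $\sigma(P, P') = \rho(P) + \rho(P')$.
\end{itemize}
\end{notation}

\begin{lemma}
\label{L: sigma}
\hfill
\begin{itemize}
\item[(a)] We have $W(k) = (D \times D)(k)$, and $\eps\calO \subseteq \sigma(W(k)) \subseteq \mm$.
\item[(b)] The morphism $\sigma$ is flat, and its generic fiber is geometrically integral.
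\end{itemize}
\end{lemma}
\begin{proof}
\hfill
\begin{itemize}
\item[(a)] This follows from Lemma \ref{L: rho}, since $z^3 + 1$ is a square for every $z \in \mm$.
\item[(b)] Flatness holds because $W$ is integral and $\sigma$ is nonconstant. Over $\overline{F}$, let $R$ be the smooth projective curve whose function field is the algebraic closure of $\overline{F}(\sigma)$ in $\overline{F}(W)$. We must show that $R \to \PP^1$ has degree one. Let $\Sigma \subseteq \A^1$ be the finite set of finite branch points of $\rho \colon D \to \PP^1$. For all but finitely many $P'$, the map $P \mapsto \rho(P) + \rho(P')$ factors through $R$. So every finite branch point of $R \to \PP^1$ lies in $\Sigma + \rho(P')$. As $\rho(P')$ takes infinitely many values, there is no such branch point. Since $\A^1$ is simply connected, the degree is one. \qedhere
\end{itemize}
\end{proof}

\begin{prop}
\label{P: base}
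Let $Y$ be a smooth geometrically integral affine variety over $F$, and let $g = (g_1, \ldots, g_M) \colon Y \to \A^M$ be a closed embedding with every $g_m$ nonconstant. From these data one can compute a closed subvariety $\overline{B} \subseteq D^{2M}$, a dense open subset $B \subseteq \overline{B}$, and a morphism $B \to Y$, all over $F$, such that:
\begin{itemize}
\item[(1)] $B$ is smooth and geometrically integral, and $B(k) = \overline{B}(k)$.
\item[(2)] If $e \in Y(k)$ lifts to $B(k)$, then $g_m(e) \in \mm$ for all $m$.
\item[(3)] If $e \in Y(k)$ and $g_m(e) \in \eps\calO$ for all $m$, then $e$ lifts to $B(k)$.
\end{itemize}
\end{prop}
\begin{proof}
For $\kappa \in (\eps\Z)^M$, define
$$B_\kappa = \{(e, w_1, \ldots, w_M) \in Y \times W^M \mid g_m(e) - \sigma(w_m) = \kappa_m \text{ for all } m\}.$$
These are fibers of a morphism $Y \times W^M \to \A^M$. By generic smoothness, and because $(\eps\Z)^M$ is Zariski dense, some $B_\kappa$ is smooth. We find one by searching with the Jacobian criterion, and call it $B$.

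By Lemma \ref{L: sigma}(b), the projection $B \to Y$ is flat. Its generic fiber is a product of base changes of the generic fiber of $\sigma$, since each $g_m - \kappa_m$ is nonconstant. So $B$ is geometrically integral. As $g$ is a closed embedding, the other projection identifies $B$ with a closed subvariety of $W^M$. Let $\overline{B}$ be its closure in $D^{2M}$. The remaining assertions follow from Lemma \ref{L: sigma}(a).
\end{proof}


\section{Proofs of the main theorems}

\subsection{Rational curves over henselian fields}

We use the following result. It was announced in \cite{OAI26}, and it follows from \cite{Mat70} and \cite{BB26}, Theorem A, which states that $\Z$ is Diophantine in $\Q$.

\begin{thm}
\label{T: H10Q}
No algorithm decides whether a polynomial with integer coefficients, in any number of variables, has a rational zero.
\end{thm}

\begin{proof}[Proof of Theorem \ref{T: main}]
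Assume first that $i \in k$. Keep the notation of Section 4, and put $\lambda = 1/2 + \eps$. Choose $\tau_1, \tau_2 \in k$ algebraically independent over $\Q(\eps)$. Replacing $\tau_\nu$ by $\tau_\nu + 1/\eps$ if necessary, we may assume that $v(\tau_\nu) < 0$. Enlarge $F$ so that it contains $i, \tau_1, \tau_2$.

Let $P \in \Z[y_1, \ldots, y_l]$ have degree $d \geq 1$. Put $r = l + 4$, and define
$$\Delta = 4 + x_{l+1}^2 + \cdots + x_{l+4}^2, \qquad H(x_1, \ldots, x_r) = \Delta^d\, P(x_1/\Delta, \ldots, x_l/\Delta).$$
This is a nonconstant polynomial over $\Z$. A rational zero of $H$ gives a rational zero of $P$. Conversely, by the four-square theorem, a rational zero of $P$ gives a zero of $H$ in $(2\Z)^r$. We will construct a variety $X$ such that $X_k$ has a rational curve if and only if $P$ has a rational zero.

Let $Y \subseteq \A^r$ be the set of $e = (e_1, \ldots, e_r)$ with all $e_j \neq -\eps$. Apply Proposition \ref{P: base} to the $2r+1$ functions
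\begin{equation}
\label{E: functions}
e_1, \ldots, e_r, \qquad \frac{\eps^2}{e_1 + \eps}, \ldots, \frac{\eps^2}{e_r + \eps}, \qquad H(\xi(e_1), \ldots, \xi(e_r)),
\end{equation}
to obtain $B \subseteq \overline{B}$. Let $z$ be the coordinate on $\PP^1$, and consider the rational functions
$$t = 1 + \rho(z), \qquad u_\nu = \tau_\nu(t + t^{-1}), \qquad \lambda_j = 1/2 + e_j$$
on $B \times \PP^1$. Let $U \subseteq B \times \PP^1$ be the open subset where $t \neq 0, \infty$, all $u_\nu \neq 0, 1, \lambda$, and all $\lambda_j \neq 0,1$. At a $k$-point of $\overline{B} \times \PP^1$ we have $t \in 1 + \mm$, hence $v(u_\nu) < 0$, and we have $\lambda_j \in 1/2 + \mm$. Therefore
\begin{equation}
\label{E: points}
U(k) = (\overline{B} \times \PP^1)(k).
\end{equation}

Let $X^\circ \to U$ be the fiber product of the $2r$ families of curves
$$C(\lambda, \lambda_j; u_\nu), \qquad 1 \leq j \leq r, \quad \nu = 1,2.$$
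This morphism is smooth and projective, and its fibers are products of curves of genus one. So $X^\circ$ is smooth and geometrically integral. Take its closure in $\overline{B} \times \PP^1 \times (\PP^3)^{2r}$, and let $X$ be a projective resolution of this closure that is an isomorphism over $X^\circ$. Resolution of singularities is algorithmic \cite{BM97}, so $X$ can be computed from $P$. The inverse image of $U$ in $X$ is $X^\circ$. By \eqref{E: points}, we have $X(k) = X^\circ(k)$.

Suppose that $P$ has a rational zero, and let $(n_1, \ldots, n_r) \in (2\Z)^r$ be a zero of $H$. Choose $e_j$ for $n_j$ as in Proposition \ref{P: slopes}(b). Then all the functions \eqref{E: functions} take values in $\eps\calO$, so $e$ lifts to a point $b \in B(k)$. Each $C(\lambda, \lambda_j; u)$ has a $k(u)$-point. Substituting $u = u_\nu(z)$, we get a rational section of $X^\circ \to U$ over $\{b\} \times \PP^1$. It extends to a rational curve on $X_k$.

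Conversely, suppose that $X_k$ has a rational curve. It meets $X^\circ$, since $X(k) = X^\circ(k)$. So it gives a nonconstant $k(T)$-point of $X^\circ$. Its projection to $B$ is a constant $b \in B(k)$, because $B$ lies in an abelian variety. Let $e \in Y(k)$ be the image of $b$. The coordinate $z$ is nonconstant, since the fibers of $X^\circ \to U$ contain no rational curves. Hence $t$ is nonconstant.

Fix $j$, and let $k_0$ be the algebraic closure of $\Q(\eps, e_j)$ in $\Omega = \overline{k}$. It has transcendence degree at most one over $\Q(\eps)$. So at least one of $\tau_1, \tau_2$ lies outside $k_0$. Applying Proposition \ref{P: detect} with this $\tau_\nu$, we find that $E_\lambda$ and $E_{\lambda_j}$ are isogenous. By Propositions \ref{P: base}(2) and \ref{P: slopes}(a), there exists $a_j \in \Q$ with $\xi(e_j) \in a_j + \mm$. The last function in \eqref{E: functions} also takes its value in $\mm$. Thus $H(a_1, \ldots, a_r) \in \Q \cap \mm = \{0\}$, and $P$ has a rational zero. By Theorem \ref{T: H10Q}, this proves the theorem when $i \in k$.

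Now suppose that $i \notin k$. Since $k$ is not real closed, $k(i)$ is not algebraically closed. So the theorem holds for $k(i)$ and some finitely generated $F' \subseteq k(i)$. Choose a finitely generated $F \subseteq k$ with $F' \subseteq F(i)$. If $X'$ is smooth, projective and geometrically connected over $F(i)$, then so is its Weil restriction $X$ over $F$. Nonconstant morphisms $\PP^1_k \to X_k$ correspond to nonconstant morphisms $\PP^1_{k(i)} \to X'_{k(i)}$. So the theorem holds for $k$ and $F$.
\end{proof}

\begin{cor}
For $k$ and $F$ as in Theorem \ref{T: main}, the positive existential theory of $k(T)$ is undecidable in the language of rings with constants from $F$ and a predicate for $k(T) \setminus k$.
\end{cor}
\begin{proof}
A projective variety has a rational curve if and only if its equations have a solution in $k(T)$ with one coordinate equal to $1$ and another coordinate nonconstant.
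\end{proof}

\subsection{Complex rational curves through two points}

This part does not use Theorem \ref{T: H10Q}. Let $f(x) = x^3 + x + 1$. The curve $E_f$ has $j$-invariant $6912/31$, so it has no complex multiplication. In the coordinates $\eta = y/x$ and $\zeta = 1/x$, the curve $K_{f,f}$ becomes
\begin{equation}
\label{E: chart}
f(u)\,\eta^2\zeta = 1 + \zeta^2 + \zeta^3.
\end{equation}
The next lemma is a form of Denef's computation in \cite{Den78}.

\begin{lemma}
\label{L: denef}
The solutions of \eqref{E: chart} in $\overline{\Q}(u)$ with $\zeta(\infty) = 0$ can be indexed as $(\eta_n, \zeta_n)$ with $n \in \Z \setminus \{0\}$, in such a way that $u\eta_n$ takes the value $1/n$ at $u = \infty$.
\end{lemma}
\begin{proof}
Equation \eqref{E: chart} forces $\zeta \neq 0$, and $x = 1/\zeta$ has a pole at $\infty$. So the morphism of Lemma \ref{L: kummer}(b) fixes the origin, and is multiplication by some $n \neq 0$. Conversely, each such $n$ gives a solution. The pullback of the local parameter $u/w$ at the origin is $x/(yw)$. Their ratio $x/(uy) = 1/(u\eta)$ therefore takes the value $n$ there.
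\end{proof}

\begin{lemma}
\label{L: embedding}
Let $V \subseteq \PP^N$ be a reduced, geometrically connected closed subscheme over a field $F$, with $V(F) \neq \emptyset$. Then $V$ is the reduced fiber over the origin of a morphism from a smooth projective geometrically connected $F$-variety $X$ to an abelian variety.
\end{lemma}
\begin{proof}
Let $Q_1, \ldots, Q_c$ be forms of a common degree that cut out $V$ as a set, and let $M_1, \ldots, M_l$ be the monomials of that degree. The equations
$$Q_j = \sum_m b_{jm} M_m, \qquad 1 \leq j \leq c,$$
define a subvariety of $\PP^N \times \A^{cl}$. It is an affine bundle over $\PP^N$, and hence smooth. Choose an open neighborhood $U$ of the origin in $E_f^{cl}$ and an \'etale map $U \to \A^{cl}$ sending the origin to $0$. Pulling back gives a smooth closed subscheme of $\PP^N \times U$ whose reduced fiber over the origin is $V$. Let $Z$ be its connected component containing $V$. It has an $F$-point, so it is geometrically connected. Let $X$ be a projective resolution of the closure of $Z$ in $\PP^N \times E_f^{cl}$ that is an isomorphism over $Z$. The inverse image of $U$ in $X$ is $Z$, so $X$ has the required fiber.
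\end{proof}

\begin{proof}[Proof of Theorem \ref{T: pointed}]
By \cite{Mat70}, there is a polynomial $P$ over $\Z$ such that $A$ is the set of first coordinates of its integer zeros. Every integer is a difference of two nonzero integers. In the equations
$$a = n_1 - n_2, \qquad P(n_1 - n_2, n_3 - n_4, \ldots, n_{r-1} - n_r) = 0,$$
substitute $n_j = 1/w_j$ and clear denominators. We get $G_1, G_2 \in \Z[a, w_1, \ldots, w_r]$ such that a complex number $m$ lies in $A$ if and only if
\begin{equation}
\label{E: system}
G_1(m, 1/n_1, \ldots, 1/n_r) = G_2(m, 1/n_1, \ldots, 1/n_r) = 0
\end{equation}
for some nonzero integers $n_1, \ldots, n_r$.

Put $u = \tau(t + t^{-1})$. In $\A^{2r+3}$ over $\Q(\tau)(t)$, with coordinates $a, h_1, h_2, \eta^{(j)}, \zeta^{(j)}$, consider the variety on which each pair $(\eta^{(j)}, \zeta^{(j)})$ satisfies \eqref{E: chart} and
\begin{equation}
\label{E: h}
(1+t)\,h_\nu = G_\nu(a, u\eta^{(1)}, \ldots, u\eta^{(r)}), \qquad \nu = 1,2.
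\end{equation}
Let $V \subseteq \PP^1 \times \PP^{2r+3}$ be the union of its closure and the two full fibers $t = 0$ and $t = \infty$. Then $V$ is geometrically connected. Let $p(m)$ be the point with $t = 0$, $a = m$, and all other affine coordinates zero. Let $q$ be the point with $t = \infty$ and all affine coordinates zero. Embed $V$ in $X$ by Lemma \ref{L: embedding}. A rational curve on $X_\C$ that meets $V_\C$ lies in $V_\C$, since its image in the abelian variety is a point.

Suppose that $m \in A$, and choose $n_1, \ldots, n_r$ as in \eqref{E: system}. Set $a = m/(1+t)$ and $(\eta^{(j)}, \zeta^{(j)}) = (\eta_{n_j}(u), \zeta_{n_j}(u))$, and define $h_1, h_2$ by \eqref{E: h}. This gives a section of $V \to \PP^1$. At both $t = 0$ and $t = \infty$ we have $u = \infty$. So $\eta^{(j)}$ and $\zeta^{(j)}$ vanish there, and $u\eta^{(j)}$ takes the value $1/n_j$. The functions $h_\nu$ vanish at $t = 0$ by \eqref{E: system}, and at $t = \infty$ because of the factor $1+t$. Hence the section passes through $p(m)$ and $q$.

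Conversely, suppose that a rational curve on $V_\C$, with parameter $T$, passes through $p(m)$ at $T = T_0$ and also passes through $q$. Then $t \in \C(T)$ is nonconstant, and the affine coordinates are elements of $\C(T)$ satisfying \eqref{E: chart} and \eqref{E: h}. By Lemmas \ref{L: rigidity} and \ref{L: kummer}(a), with $k_0 = \overline{\Q}$ and $\Omega = \C$, each $\eta^{(j)}$ and $\zeta^{(j)}$ lies in $\overline{\Q}(u)$. At $T_0$ we have $u = \infty$ and $\zeta^{(j)} = 0$. By Lemma \ref{L: denef}, the value of $u\eta^{(j)}$ at $T_0$ is $1/n_j$ for some nonzero integer $n_j$. Evaluating \eqref{E: h} at $T_0$ gives \eqref{E: system}, so $m \in A$.

The last assertion of the theorem follows by taking $A$ to be listable but not decidable.
\end{proof}


\end{document}
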